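\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}

\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\socle}{\operatorname{socle}}
\newcommand{\ann}{\operatorname{Ann}}
\newcommand{\ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trdeg}{\operatorname{trdeg}}
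\newcommand{\sext}{\operatorname{\mathcal{E}\!\mathit{xt}}}
\newcommand{\shom}{\operatorname{\mathcal{H}\!\mathit{om}}}
\newcommand{\lomega}{\tilde{\omega}}
\newcommand{\tfs}{T\!f\!S_2}
\newcommand{\Ac}[1]{({\rm A}_{#1})}

\begin{document}

\title{Duality after blowing up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the duality of torsion free, $S_2$ sheaves on a noetherian scheme comes from a dualizing sheaf on a Cohen--Macaulay blow-up. We also construct Gorenstein blow-ups that leave the Gorenstein locus unchanged, and find the obstruction to this on non-reduced schemes.
\end{abstract}

\maketitle

A noetherian scheme need not have a dualizing sheaf, even if it is Cohen--Macaulay (CM). Koll\'ar \cite{kol} showed that a part of duality theory survives nonetheless. Let $X$ be a noetherian, $S_2$ scheme. A coherent, torsion free, $S_2$ sheaf $\lomega_X$ is called {\it $\tfs$-dualizing} if
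$$
M\to \shom_X\bigl(\shom_X(M,\lomega_X),\lomega_X\bigr)
$$
is an isomorphism for every coherent, torsion free, $S_2$ sheaf $M$. His main existence theorem \cite[Thm.2]{kol} gives such a sheaf whenever the normalization of $\red X$ is finite, and \cite[Thm.43]{kol} gives the exact criterion.

These are theorems about codimension $\leq 1$. Let us say that a coherent sheaf $\omega$ on a scheme $Y$ is {\it dualizing at} $y\in Y$ if $\cO_{y,Y}$ is CM and $\omega_y$ is its dualizing module. If this holds at every point, then $\omega$ is a {\it dualizing sheaf}; in particular $Y$ is then CM. A torsion free, $S_2$ sheaf on $X$ is $\tfs$-dualizing iff it is dualizing at the points of codimension $\leq 1$ \cite[27, 35, 36]{kol}. On $X$ itself one cannot in general reach codimension 2; see (\ref{ufd.exmp}). We show that on a blow-up one can reach any codimension, under conditions that are also necessary.

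\begin{defn}\label{A.defn}
For $1\leq c\leq\infty$ let $X^{\leq c}$ be the set of points $x\in X$ with $\codim x:=\dim\cO_{x,X}\leq c$. We say that $X$ satisfies $\Ac{c}$ if
\begin{enumerate}
\item the formal fibers of $\cO_{x,X}$ are Gorenstein for every $x\in X^{\leq c}$, and
\item every integral, closed subscheme $Z\subset X$ has a dense, open subset $Z^0$ such that $Z$ is Gorenstein at the points of $Z^0\cap X^{\leq c}$.
\end{enumerate}
\end{defn}

Condition $\Ac{1}$ is the criterion of \cite[Thm.43]{kol}, and it holds if the normalization of $\red X$ is finite. Quasi-excellent schemes satisfy $\Ac{\infty}$.

\begin{thm}\label{main.thm}
Let $X$ be a noetherian, $S_2$ scheme and $1\leq c\leq \infty$. The following are equivalent.
\begin{enumerate}
\item $X$ satisfies $\Ac{c}$.
\item $X$ has a $\tfs$-dualizing sheaf, and every such sheaf can be written as
$$
\lomega_X\cong\pi_*\omega_Y,
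$$
where $\pi:Y\to X$ is a blow-up whose center has codimension $\geq 2$, and $\omega_Y$ is a coherent sheaf that is dualizing at every point over $X^{\leq c}$.
\item There are a proper surjection $Y\to X$ and a coherent sheaf on $Y$ that is dualizing at every point over $X^{\leq c}$.
\end{enumerate}
\end{thm}

The case $c=1$ contains both of Koll\'ar's theorems. For $c=\infty$ the scheme $Y$ is CM, $\omega_Y$ is a dualizing sheaf, and
$$
\shom_X(M,\lomega_X)\cong\pi_*\shom_Y(\pi^*M,\omega_Y).
$$
Thus $\tfs$-duality is the push-forward of ordinary duality, although $X$ may have no dualizing complex. A version without the $S_2$ assumption is (\ref{ext.thm}).

The best outcome would be a Gorenstein $Y$, obtained without changing the points where $X$ is already Gorenstein. This is possible as long as the generic nilpotent structure of $X$ is mild.

\begin{thm}\label{gor.thm}
Let $X$ be a noetherian, Nagata scheme satisfying $\Ac{\infty}$, for example a quasi-excellent one, and $U\subset X$ a dense, open, Gorenstein subscheme. Assume that the local rings at the generic points of $X$ have embedding dimension $\leq 1$. Then $X$ has a Gorenstein blow-up whose center is disjoint from $U$.
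\end{thm}

The assumption on the generic points holds if $X$ is reduced, and more generally if its irreducible components have multiplicity $\leq 3$. This is sharp. With multiplicity 4 the conclusion fails for a curve (\ref{curve.exmp}), and also for a CM threefold with a single non-Gorenstein point (\ref{3fold.exmp}). The reason is a symmetric bilinear form attached to each generic point. In (\ref{iff.thm}) we give a necessary and sufficient condition for the Gorenstein blow-ups to be cofinal among those with center disjoint from $U$.

\begin{cor}\label{comp.cor}
Let $U$ be a reduced, Gorenstein scheme, separated and of finite type over a noetherian, quasi-excellent scheme $S$. Then $U$ is the complement of an effective Cartier divisor in a proper $S$-scheme that is Gorenstein. In particular, a smooth, proper variety over a number field has a proper, flat, Gorenstein model over the ring of integers.
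\end{cor}

The equality of Serre and Reid studied in \cite[Thm.3]{kol} acquires a meaning in all codimensions.

\begin{cor}\label{serre.cor}
Let $X$ be a noetherian, reduced, $S_2$, Nagata scheme satisfying $\Ac{\infty}$, with normalization $\nu:\bar X\to X$ and conductors $D\subset X$, $\bar D\subset\bar X$. Then $\nu_*[\bar D]=2[D]$ iff $X$ has a Gorenstein blow-up whose center has codimension $\geq 2$. In this case every $\tfs$-dualizing sheaf is the push-forward of a line bundle from such a blow-up.
\end{cor}

If Gorenstein points of codimension $\geq 2$ may be changed, then we can allow arbitrary nilpotents.

\begin{thm}\label{weak.thm}
Let $X$ be a noetherian, $S_2$ scheme with a dualizing complex and an ample line bundle. If $X$ is Gorenstein in codimension $\leq 1$, then it has a Gorenstein blow-up that is an isomorphism over $X^{\leq 1}$.
\end{thm}

We do not know whether the dualizing complex and the ample line bundle can be replaced here by $\Ac{\infty}$. None of our blow-ups is claimed to be normal.

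\begin{say}[Earlier work]
The existence of dualizing complexes under conditions like $\Ac{\infty}$ was studied by Ogoma \cite{ogo}. Building on \cite{hin}, Lyu \cite{lyu} proved that they exist \'etale locally on finite dimensional, quasi-excellent schemes. He also treats dimension 1 and proves openness results of the same kind as (\ref{open.lem}--\ref{open.cor}). For $F$-finite schemes they exist globally \cite{bbst}.

CM blow-ups were constructed by Faltings \cite{fal}, Kawasaki \cite{kaw} and \v{C}esnavi\v{c}ius \cite{ces}; the last of these preserve the CM locus. Theorem~\ref{gor.thm} is the Gorenstein counterpart of \cite{ces}. Even for complex varieties it is not given by a resolution of singularities, which changes every singular point. We use Kawasaki's local theorem (\ref{kaw.thm}), and we take two ideas from \cite{ces}: the noetherian induction that leads to a complete local base, and the use of a multiple of the boundary as the first parameter. Normal CM models are the subject of \cite{bro} and of the preprint \cite{mac}. We do not use them, but the last clause of (\ref{cm.prop}) should be compared with them.
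\end{say}

\medskip
\noindent{\bf Conventions.} Schemes are noetherian. A scheme is $G_1$ if it is Gorenstein at its points of codimension $\leq 1$.

\section{Admissible blow-ups}

\begin{say}\label{adm.say}
Let $j:U\hookrightarrow X$ be an open subscheme. A {\it $U$-admissible blow-up} is the blow-up of a closed subscheme disjoint from $U$. We identify $U$ with its preimage. The following facts are standard.

(\ref{adm.say}.1) A composite of $U$-admissible blow-ups is again one \cite[Tag 080L]{stacks}. Blowing up $X\setminus U$ makes the complement of $U$ the support of an effective Cartier divisor, and further blow-ups preserve this.

(\ref{adm.say}.2) Assume that $X\setminus U$ is the support of an effective Cartier divisor $F$, and let $\cA\subset j_*\cO_U$ be a coherent $\cO_X$-subalgebra. Then $\spec_X\cA\to X$ is a $U$-admissible blow-up. Indeed, $\cA(-nF)$ is an ideal of $\cO_X$ for $n\gg 1$, and its $m$th power is $\cA(-mnF)$.

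(\ref{adm.say}.3) A line bundle on $U$ extends to a line bundle on some $U$-admissible blow-up. To see this, apply flattening \cite[I.5.2.2]{rg} to a coherent extension.
\end{say}

\begin{defn}\label{prep.defn}
Let $U\subset X$ be open and $\omega_U$ a dualizing sheaf on $U$. We call $(X,U,\omega_U)$ {\it prepared} if $X$ has an ample line bundle, $X\setminus U$ is the support of an effective Cartier divisor $F$, and $X$ has a dualizing complex $\omega^\bullet_X$ whose restriction to $U$ is $\omega_U$, placed in degree $0$.

We list some consequences, using \cite[Chap.V]{rd}. The associated points of $X$ are the generic points of $U$. The codimension function of $\omega_X^\bullet$ vanishes at these, so it equals $x\mapsto\codim x$. Thus $X$ is finite dimensional, and its local rings are catenary and equidimensional. On the CM locus, which is open, $\omega_X^\bullet$ is a dualizing sheaf in degree $0$. The Gorenstein locus is also open.

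(\ref{prep.defn}.1) If $\pi:Y\to X$ is a $U$-admissible blow-up, then $(Y,U,\omega_U)$ is prepared, with dualizing complex $\pi^!\omega_X^\bullet$. Comparing the codimension functions gives
$$
\codim y=\codim \pi(y)-\trdeg k(y)/k(\pi(y)).
$$

(\ref{prep.defn}.2) For a coherent sheaf $M$ set $E^q(M):=\sext^q_X(M,\omega_X^\bullet)$. If $\codim x=e$, then $H^{e-q}_x(M_x)$ is the Matlis dual of $E^q(M)_x$, so the two have the same annihilator. In particular $E^q(M)_x=0$ if $e<q$, and also if $e=q$ and $x$ is not an associated point of $M$.

(\ref{prep.defn}.3) If $i:V\hookrightarrow X$ is open and CM, and $X\setminus V$ has codimension $\geq 2$, then $i_*\cO_V$ is coherent. Indeed, $\omega:={\mathcal H}^0(\omega^\bullet_X)$ is the kernel of the first map $K^0\to K^1$ of the residual complex, where $K^q$ is a sum of injective hulls of residue fields of points of codimension $q$. So $\omega$ has depth $\geq 2$ along $X\setminus V$. The same then holds for $\shom_X(\omega,\omega)$, which is therefore equal to $i_*\cO_V$.
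\end{defn}

\begin{lem}\label{prep.lem}
Let $X$ be a scheme with a dualizing complex and an ample line bundle, $U\subset X$ open and $\omega_U$ any dualizing sheaf on $U$. Then $(Y,U,\omega_U)$ is prepared for some $U$-admissible blow-up $Y\to X$.
\end{lem}

Proof. Blow up $X\setminus U$, and then adjoin the idempotents of $H^0(U,\cO_U)$ using (\ref{adm.say}.2). Treating the connected components separately, we may assume that $U$ is connected. By the uniqueness of dualizing complexes, after a shift we have $\omega_U\cong L\otimes\omega_X^\bullet|_U$ for a line bundle $L$ on $U$. Extend $L$ by (\ref{adm.say}.3), and twist the dualizing complex by the extension. \qed

\section{Cohen--Macaulay and Gorenstein models}

For a finite module $N$ over a local ring $(A,\fm)$ set $\fa(N):=\prod_{q<\dim N}\ann H^q_{\fm}(N)$. We need the following case of \cite[Thm.4.1]{kaw}; see also \cite[Sec.3]{ces}.

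\begin{thm}[Kawasaki]\label{kaw.thm}
Let $A$ be an equidimensional local ring with a dualizing complex and $f_1,\dots,f_r$ part of a system of parameters. Assume that $f_i\in\fa\bigl(A/(f_1,\dots,f_{i-1})\bigr)$ for every $i$, and that $A/(f_1,\dots,f_r)$ is CM. Then the blow-up of $\spec A$ along $\prod_{i=1}^r(f_1,\dots,f_i)$ is CM. \qed
\end{thm}

Applied to $X$ directly, this creates exceptional divisors over the worst points of $X$, and gives no control of the local rings along them. We apply it instead to all sufficiently large thickenings of an auxiliary divisor at once. This saves one parameter, and no divisor then lies over the bad locus.

\begin{prop}\label{cm.prop}
Let $(X,U,\omega_U)$ be prepared. There is a $U$-admissible blow-up $Y\to X$, which is an isomorphism over $X^{\leq 1}$, such that $Y$ is CM. If $U$ is Gorenstein and $X$ is $G_1$, then we can choose $Y$ to be $G_1$ as well.
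\end{prop}

Proof. Let $Z\subset X$ be the non-CM locus, or the non-Gorenstein locus in the second case. It is closed, contained in $F$ and has codimension $\geq 2$. Let $H$ be ample. Recall that, given an ideal sheaf $\fb$ and finitely many points outside $V(\fb)$, some $\fb\otimes H^m$ has a section that vanishes at none of these points \cite[II.4.5.4]{ega}. So there is an effective Cartier divisor $G\supset Z$ that contains no generic point of $F$. We write $t$ and $g$ for local equations of $F$ and $G$. Set $s:=\dim X+1$.

\medskip
{\it Claim \ref{cm.prop}.1.} There are sections $f_1,\dots,f_s$ of line bundles such that, with $W_i:=V(f_1,\dots,f_i)$ and $W_0:=X$, the following hold.
\begin{enumerate}
\item[(a)] $W_1$ is a positive multiple of $F$.
\item[(b)] $W_i$ has pure codimension $i$ and $W_i\cap G$ has pure codimension $i+1$. (They may be empty, and $W_s=\emptyset$.)
\item[(c)] For all $n\gg1$, all $i$ and all $x\in W_{i-1}\cap G$ we have
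$$
f_i\in\fa\bigl(\cO_{x,X}/(g^n,f_1,\dots,f_{i-1})\bigr).
$$
\end{enumerate}

Proof. Assume that $f_1,\dots,f_{i-1}$ are chosen. Let $T\subset L:=\cO_{W_{i-1}}$ be the subsheaf of sections killed by a power of $g$, and set $\bar L:=L/T$. If $g^nT=0$, then locally we have exact sequences
$$
0\to T\to L/g^nL\to \bar L/g^n\bar L\to 0
\quad\text{and}\quad
0\to \bar L\stackrel{g^n}{\longrightarrow}\bar L\to \bar L/g^n\bar L\to 0.
$$
Hence $E^q(L/g^nL)$ is killed by the $q$th factor of
$$
\fb_i:=\prod_{q>i}\ann E^q(T)\cdot\ann E^{q}(\bar L)\cdot\ann E^{q-1}(\bar L).
$$
This ideal does not depend on $n$. At $x\in W_{i-1}\cap G$ the module $L_x/g^nL_x$ has dimension $\codim x-i$. So (\ref{prep.defn}.2) gives that $(\fb_i)_x\subset\fa(L_x/g^nL_x)$.

The associated points of $\bar L$ lie in $X\setminus G$, where $X$ and $W_{i-1}$ are CM. They thus have codimension $i-1$. By (\ref{prep.defn}.2) again, $V(\fb_i)$ has codimension $\geq i+1$. If $i\geq 2$, we can therefore choose a section $f_i$ of some $\fb_i\otimes H^m$ that vanishes at no generic point of $W_{i-1}$ or of $W_{i-1}\cap G$. If $i=1$, then $T=0$ and $V(\fb_1)\subset F$, so we can take $f_1=t^m$ for $m\gg 1$. \qed
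\medskip

Set $X_1:=X$, and let $X_i\to X_{i-1}$ be the blow-up of the preimage of $W_i$. Then $p:X':=X_s\to X$ is the blow-up of $\prod_i(f_1,\dots,f_i)$, and it is $U$-admissible.

\medskip
{\it Claim \ref{cm.prop}.2.} The set $B:=p^{-1}(F\cap G)$ has codimension $\geq 2$ in $X'$. Its complement is CM, and Gorenstein in the second case.
\medskip

Proof. The preimage of $W_{i-1}$ in $X_{i-1}$ is a Cartier divisor, so the center of $X_i\to X_{i-1}$ is locally defined by 2 equations. The fibers of this map thus have dimension $\leq 1$. If $y\in X_i$ lies over $x\in W_r\setminus W_{r+1}$ with $r\geq 1$, then (\ref{prep.defn}.1) gives
$$
\codim y\geq \codim x-\min\{i,r\}+1.
$$
If $x\in G$, then $\codim x\geq r+1$, hence $\codim y\geq 2$. This proves the first assertion. The same inequality shows that the center of $X_i\to X_{i-1}$ has codimension $\geq i-(i-2)=2$. Wherever $X_{i-1}$ is CM, its 2 equations therefore form a regular sequence, and $X_i$ is locally a Cartier divisor in $\PP^1\times X_{i-1}$. By induction $p^{-1}(X\setminus G)$ is CM, respectively Gorenstein. Finally $X'\setminus B=U\cup p^{-1}(X\setminus G)$. \qed
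\medskip

Let $\cA$ be the push-forward of $\cO_{X'\setminus B}$ to $X'$. It is coherent by (\ref{prep.defn}.3).

\medskip
{\it Claim \ref{cm.prop}.3.} If $y\in B$ has codimension $e$, then $\cA_y$ has depth $e$.
\medskip

Proof. Set $R:=\cO_{y,X'}$. Both $t$ and $g$ are non-zerodivisors in $R$, and $\cA_y=R[1/t]\cap R[1/g]$. Let $C_n$ be the quotient of $R/g^nR$ by its $t$-power torsion. Since $\cA_y/R$ is the $t$-power torsion of $R[1/g]/R=\varinjlim R/g^nR$, we have an exact sequence
$$
0\to\cA_y\to R[1/g]\to\varinjlim C_n\to 0.
$$
Now $C_n$ is a local ring of the strict transform of $nG$, that is, of the blow-up of $nG$ along $\prod_i(f_1,\dots,f_i)$. Say $x:=p(y)\in W_r\setminus W_{r+1}$. For $n\gg1$, (\ref{kaw.thm}) applies to $\cO_{x,X}/(g^n)$ and $f_1,\dots,f_r$. Its hypotheses follow from (\ref{cm.prop}.1); the last quotient is CM because (c) holds for the unit $f_{r+1}$. Thus $C_n$ is CM. By (\ref{cm.prop}.2) no minimal prime of $gR$ contains $t$, so $\dim C_n=e-1$.

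Local cohomology commutes with direct limits and vanishes on $R[1/g]$. Hence $H^q_y(\cA_y)\cong\varinjlim H^{q-1}_y(C_n)=0$ for $q<e$. \qed
\medskip

Thus $Y:=\spec_{X'}\cA$ is CM. It is a $U$-admissible blow-up of $X$ by (\ref{adm.say}.1--2), and $Y\to X$ is an isomorphism outside $W_2\cup(F\cap G)$. By (\ref{prep.defn}.1) the points of $Y^{\leq 1}$ lie over $X'\setminus B$, where $Y=X'$. So $Y$ is $G_1$ in the second case. \qed

\medskip
The passage from $G_1$ to Gorenstein takes one more blow-up, given by an anticanonical pencil.

\begin{prop}\label{pencil.prop}
Let $U$ be Gorenstein and $(X,U,\cO_U)$ prepared. If $X$ is $G_1$, then it has a $U$-admissible blow-up that is Gorenstein and is an isomorphism over $X^{\leq 1}$.
\end{prop}

Proof. By (\ref{cm.prop}) we may assume that $X$ is CM. It has a dualizing sheaf $\omega$ with $\omega|_U\cong\cO_U$. After replacing $\omega$ by $\omega(-nF)$, this isomorphism extends to a map $a:\omega\to\cO_X$.

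The sheaf $\shom_X(\omega,\cO_X)$ is invertible at the generic points $\eta_i$ of $F$. Let $H$ be ample and $m\gg1$. For each $i$ there is a map $\omega\to H^m$ that is an isomorphism at $\eta_i$ and is zero modulo the maximal ideal at the other $\eta_j$. The sum $b:\omega\to H^m$ of these maps is an isomorphism at every $\eta_i$.

Let $\rho:P\to X$ be the $\PP^1$-bundle associated to $\cO_X\oplus H^{m}$, with homogeneous coordinates $u\in H^0(P,\cO_P(1))$ and $v\in H^0(P,\cO_P(1)\otimes\rho^*H^{-m})$. Let $Y\subset P$ be defined by the image of
$$
ua-vb:\ \rho^*\omega\otimes\cO_P(-1)\to\cO_P.
$$
The source is a dualizing sheaf on $P$. The map is generically an isomorphism, hence injective. If a proper ideal of a CM local ring is a dualizing module, then it has height 1 and the quotient is Gorenstein \cite[3.3.18]{bh}. So $Y$ is Gorenstein and of pure codimension 1 in $P$.

Wherever $a$ or $b$ is an isomorphism, $Y$ is a section of $\rho$. This applies over $U$ and at the $\eta_i$. Thus $Y$ contains no generic point of $\rho^{-1}(F)$, so all of its associated points lie over $U$. Therefore $Y$ is the scheme theoretic closure of the graph of $b/a\in H^0(U,H^m)$. For $q\gg 1$ this is the blow-up of the ideal locally generated by $t^q$ and $t^qb/a$, where $t$ is an equation of $F$. \qed

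\begin{say}[Proof of Theorem \ref{weak.thm}]
Since $X$ is catenary and $S_2$, its local rings are equidimensional \cite[IV.5.10.9]{ega}. After a shift on each connected component, the dualizing complex is thus in degree $0$ at all generic points. It is then isomorphic to the structure sheaf on a dense, open subset $U$. We may shrink $U$ to be the complement of an ample Cartier divisor. Now (\ref{pencil.prop}) applies. \qed
\end{say}

\section{Existence of dualizing sheaves}

In order to remove the dualizing complex and the ample line bundle, we need an openness statement and descent from the completion. We use \cite[3.3.14]{bh} several times. It says that, for a flat local homomorphism $A\to A'$ and a finite $A$-module $\omega$, the module $\omega\otimes_AA'$ is dualizing iff $\omega$ is dualizing and the closed fiber is Gorenstein.

\begin{lem}\label{open.lem}
Let $\omega$ be a coherent sheaf on $Y$ that is dualizing at $w\in Y$, and let $W$ be the closure of $w$ with its reduced structure. There is a dense, open subset $W^0\subset W$ such that, for $y\in W^0$, the sheaf $\omega$ is dualizing at $y$ iff $W$ is Gorenstein at $y$.
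\end{lem}

Proof. We may shrink $Y$ around $w$. A system of parameters at $w$ is a regular sequence on $\cO_Y$ and on $\omega$ near $w$. Dividing by it does not change the question \cite[3.1.16]{bh}, so we may assume that $W=\red Y$. Let $\fn$ be the nilradical. After shrinking, the $\fn^i/\fn^{i+1}$ are free $\cO_W$-modules, $\shom_Y(\cO_W,\omega)\cong\cO_W$ and $\sext^1_Y(\cO_W,\omega)=0$. Induction on $i\geq 1$ gives that $\sext_Y^{i+1}(\cO_W,\omega)\cong\sext^i_Y(\fn,\omega)=0$. Therefore
$$
\ext^i_{\cO_{y,Y}}\bigl(k(y),\omega_y\bigr)\cong\ext^i_{\cO_{y,W}}\bigl(k(y),\cO_{y,W}\bigr)
\quad\text{for all $i$ and $y$.}
$$
The $\fn$-adic filtration also shows that $\cO_{y,Y}$ is CM whenever $\cO_{y,W}$ is. The claim now follows from the Ext characterizations of dualizing modules and of Gorenstein rings. \qed

\begin{cor}\label{open.cor}
Let $X$ satisfy $\Ac{c}$, let $Y\to X$ be of finite type and $\omega$ coherent on $Y$. Call $y\in Y$ {\em bad} if it lies over $X^{\leq c}$ and $\omega$ is not dualizing at $y$. Let $N(\omega)\subset Y$ be the closure of the set of bad points. Then every point of $N(\omega)$ over $X^{\leq c}$ is bad. In particular the generic points of $N(\omega)$ are bad.
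\end{cor}

Proof. Let $W$ be an irreducible component of $N(\omega)$, with reduced structure and generic point $w$. The bad points are dense in $W$, so $w$ lies over $X^{\leq c}$. Being dualizing is stable under generization, hence it is enough to show that $w$ is bad.

Let $Z\subset X$ be the closure of the image of $W$. Writing $k(W)/k(Z)$ as a tower of simple extensions, we see that a dense, open subset of $W$ is flat over $Z$ with complete intersection fibers. By (\ref{A.defn}.2) a smaller one is Gorenstein at all of its points over $X^{\leq c}$. If $w$ were not bad, then by (\ref{open.lem}) a dense, open subset of $W$ would contain no bad points, a contradiction. \qed

\begin{say}[Completion]\label{compl.say}
Let $(R,\fm)$ be a local ring with Gorenstein formal fibers, $Y$ a projective $R$-scheme and $h:\hat Y:=Y\times_R\hat R\to Y$ the projection. Write $Y^\circ$ and $\hat Y^\circ$ for the complements of the closed fibers.

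The scheme $\hat Y$ has a dualizing complex and an ample line bundle. The map $h$ is faithfully flat. Its fibers are obtained from formal fibers of $R$ by finitely generated field extensions, so they are Gorenstein. It is an isomorphism modulo every power of $\fm$. Hence it identifies the complete local rings along the closed fibers, and every $\hat Y^\circ$-admissible blow-up of $\hat Y$ is the base change of a $Y^\circ$-admissible blow-up of $Y$.
\end{say}

\begin{lem}\label{local.lem}
In the situation of (\ref{compl.say}), every dualizing sheaf $\omega^\circ$ on $Y^\circ$ extends to a dualizing sheaf on a $Y^\circ$-admissible blow-up of $Y$. If $Y=\spec R$ is 1-dimensional and CM, then no blow-up is needed.
\end{lem}

Proof. The sheaf $h^*\omega^\circ$ is dualizing on $\hat Y^\circ$. By (\ref{prep.lem}), (\ref{cm.prop}) and (\ref{compl.say}), after replacing $Y$ by an admissible blow-up, it extends to a dualizing sheaf $\hat\omega$ on $\hat Y$. In the 1-dimensional case this holds at once, since $\hat R$ has a dualizing module and any two dualizing sheaves on the Artin scheme $\hat Y^\circ$ are isomorphic.

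The map $h$ is affine, flat and an isomorphism over the closed fiber. So formal gluing \cite[Tag 05E5]{stacks} gives a quasi-coherent extension $\omega$ of $\omega^\circ$ such that $h^*\omega\cong\hat\omega$. By faithful flatness $\omega$ is coherent and dualizing. \qed

\begin{thm}\label{ext.thm}
Let $X$ satisfy $\Ac{c}$, let $U\subset X$ be dense and open, and let $\omega_U$ be a coherent sheaf on $U$ that is dualizing at the points of $U\cap X^{\leq c}$. Let $Y_0\to X$ be a $U$-admissible blow-up. Then there is a $U$-admissible blow-up $Y\to Y_0$ on which $\omega_U$ extends to a coherent sheaf that is dualizing at every point over $X^{\leq c}$.

If $c=1$, $X$ is $S_1$ and $Y_0=X$, then we can take $Y=X$.
\end{thm}

Proof. Start with $Y=Y_0$ and any coherent extension $\omega$ of $\omega_U$. Let $T\subset X\setminus U$ be the image of $N(\omega)$; it is closed. By noetherian induction it is enough to make $T$ strictly smaller whenever it is not empty.

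Let $x$ be a generic point of $T$. By (\ref{open.cor}) $x\in X^{\leq c}$, so $R:=\cO_{x,X}$ has Gorenstein formal fibers. On $Y_R$ the sheaf $\omega$ is dualizing outside the closed fiber. By (\ref{local.lem}) there are a blow-up $Y'_R\to Y_R$ with center supported in the closed fiber, and a dualizing sheaf $\omega'_R$ on it that agrees with $\omega$ outside that fiber. Let $Y'\to Y$ be the blow-up of the scheme theoretic closure of this center. It is an isomorphism over $X\setminus T$, and its base change to $R$ is $Y'_R$.

The sheaf $\omega'_R$, together with its identification with $\omega$ outside $T$, spreads out over a neighborhood $V$ of $x$. We get a coherent sheaf over $V\cup(X\setminus T)$, and extend it to a coherent sheaf $\omega'$ on $Y'$. Then $N(\omega')$ lies over $T$. There are no bad points over $x$, so by (\ref{open.cor}) the image of $N(\omega')$ does not contain $x$.

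Under the last assumptions every $R$ that occurs is 1-dimensional and CM, so nothing is ever blown up. \qed

\medskip
The converse also holds for arbitrary $X$.

\begin{prop}\label{conv.prop}
Let $Y\to X$ be a proper surjection and $\omega$ a coherent sheaf on $Y$ that is dualizing at every point over $X^{\leq c}$. Then $X$ satisfies $\Ac{c}$.
\end{prop}

Proof. For $z\in X^{\leq c}$ choose a closed point $w$ of the fiber over $z$. Let $Z$ and $W$ be their reduced closures, and $W^0$ as in (\ref{open.lem}). Over a dense, open subset $Z^0\subset Z$ the map $W\to Z$ is finite and flat, and the preimage of $Z^0$ is contained in $W^0$. Thus $W$ is Gorenstein over $Z^0\cap X^{\leq c}$, and flat descent gives (\ref{A.defn}.2). If the generic point of $Z$ is not in $X^{\leq c}$, then that condition is empty.

Next let $x\in X^{\leq c}$ and $R:=\cO_{x,X}$. The pull-back of $\omega$ to $Y_{\hat R}$ is dualizing along the closed fiber, where the complete local rings are unchanged. By properness it is dualizing everywhere. So the fibers of $Y_{\hat R}\to Y_R$ are Gorenstein. For $z\in\spec R$ and $w$ as above, $\hat R\otimes_Rk(w)$ is thus Gorenstein, and then so is $\hat R\otimes_Rk(z)$. \qed

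\begin{say}[Proof of Theorem \ref{main.thm}]\label{main.pf}
Clearly (2) implies (3), and (3) implies (1) by (\ref{conv.prop}).

Assume (1); then $\Ac{1}$ also holds. Take a coherent sheaf that is dualizing at the generic points of $X$. Applying (\ref{open.cor}) and the last part of (\ref{ext.thm}) with $c=1$, we get a coherent sheaf on $X$ that is dualizing along $X^{\leq 1}$. Since $X$ is $S_2$, it has a torsion free, $S_2$ hull \cite[Thm.17]{kol}. The hull has the same stalks along $X^{\leq 1}$, so it is $\tfs$-dualizing.

Now let $\lomega_X$ be any $\tfs$-dualizing sheaf and set $U:=X\setminus N(\lomega_X)$, formed with the given $c$. Then $X^{\leq 1}\subset U$ by (\ref{open.cor}). Apply (\ref{ext.thm}) to $\lomega_X|_U$, with $Y_0$ the blow-up of $X\setminus U$. We get $\pi:Y\to X$ and a sheaf $\omega$, and $Y\setminus U$ is the support of an effective Cartier divisor $F$. We may divide $\omega$ by its subsheaf of sections supported on $F$, since this changes no stalk where $\omega$ is dualizing. With $j:U\hookrightarrow X$ we then have
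$$
\textstyle\bigcup_n\pi_*\bigl(\omega(nF)\bigr)=j_*(\lomega_X|_U)=\lomega_X,
$$
the last equality by the $S_2$ condition. As $\lomega_X$ is coherent, the union stabilizes. Take $\omega_Y:=\omega(nF)$ for $n\gg1$. \qed
\end{say}

\section{Gorenstein orders}

Let $A$ be a 1-dimensional, CM local ring with total ring of quotients $Q$. An {\it order} over $A$ is a finite $A$-algebra $B$ such that $A\subset B\subset Q$. If $A$ is reduced with finite normalization, then the normalization is a Gorenstein order. In general the existence of a Gorenstein order is governed by a bilinear form.

\begin{say}[The form of a Gorenstein Artin ring]\label{form.say}
Let $(Q,\fn)$ be a Gorenstein, Artin local ring with residue field $K$. We apply the usual isotropic reduction of Witt theory, as in \cite{qss}, to the multiplication of $Q$. Fix an ideal $I$ that is maximal subject to $I^2=0$, and set $J:=\ann I$. Then $\ann J=I$, so multiplication gives a perfect pairing between $Q/J$ and $I$, and of $J/I$ with itself.

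If $m\geq 1$ and $\fn^{m+1}J\subset I$, then $(\fn^mJ+I)^2=0$, hence $\fn^mJ\subset I$. By descending induction $\fn J\subset I$. Thus $J/I$ is a $K$-vector space with a non-degenerate, symmetric form
$$
b_Q:J/I\times J/I\to\socle(Q)\cong K.
$$
Let $V$ be a DVR with quotient field $K$. We say that $b_Q$ has {\it good reduction} at $V$ if it restricts to a perfect pairing $M\times M\to\Lambda$ for some $V$-lattices $M\subset J/I$ and $\Lambda\subset\socle(Q)$. This always holds if $\dim_KJ/I\leq 1$, in particular if $\fn$ is principal.
\end{say}

\begin{say}[Lattices]\label{lattice.say}
Let $A$ be a 1-dimensional, CM local ring whose total ring of quotients is the above $Q$. Assume that $A$ has a dualizing module $\omega$, and embed it into $Q$. A {\it lattice} in a finite $Q$-module is a finite $A$-submodule that spans it. A lattice $L\subset Q$ has a dual
$$
L^*:=\{q\in Q: qL\subset\omega\}=\Hom_A(L,\omega).
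$$
It also induces lattices $\gr_0L\subset Q/J$, $\gr_1L\subset J/I$ and $\gr_2L\subset I$. Their duals are defined in the same way, using the pairings of (\ref{form.say}). On torsion free modules $\Hom_A(-,\omega)$ is exact and involutive \cite[3.3.10]{bh}. Hence it preserves colengths, and
$$
\gr_i(L^*)=(\gr_{2-i}L)^*.
\eqno{(\ref{lattice.say}.1)}
$$
If $B$ is an order, then $B^*$ is its dualizing module. So $B$ is Gorenstein iff $B^*=B$ holds after multiplying $\omega$ by a unit of $Q$. In this case $\gr_1B$ is self-dual by (\ref{lattice.say}.1).
\end{say}

When $J=I$, the following construction is Fossum's extension of a ring by its dualizing module \cite{fos}.

\begin{prop}\label{order.prop}
Let $A$ be a 1-dimensional, CM local ring such that $V:=A/\sqrt0$ is a DVR and the total ring of quotients $Q$ is Gorenstein. Then there is a Gorenstein order over $A$ iff $b_Q$ has good reduction at $V$.
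\end{prop}

Proof. The formal fibers of $A$ are fields, so $A$ has a dualizing module $\omega\subset Q$ by (\ref{local.lem}). Lattices in $J/I$ are $V$-lattices, and their duals are taken with respect to $\omega\cap\socle(Q)$. So if $B$ is a Gorenstein order, then $\gr_1B$ shows that $b_Q$ has good reduction.

Conversely, let $M$ and $\Lambda$ be as in (\ref{form.say}). If $Q$ is a field, then $A=V$ is Gorenstein. Otherwise $I\neq 0$, hence $\socle(Q)\subset I$. Multiplying $\omega$ by a unit of $Q$, we achieve that $\omega\cap\socle(Q)=\Lambda$. Lift $M$ to a finite $A$-submodule $\tilde M\subset J$, and let $t\in A$ be a parameter. Set $\omega_n:=t^{-2n}\omega$ and
$$
B:=A+t^{-n}\tilde M+(\omega_n\cap I).
$$
This is an order, since $IJ=0$ and $(t^{-n}\tilde M)^2\subset t^{-2n}\Lambda\subset\omega_n\cap I$. Choose $n$ so large that $B\subset\omega_n$ and $\gr_1A\subset t^{-n}M$. Then
$$
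\gr_0B=\gr_0A,\qquad \gr_1B=t^{-n}M,\qquad \gr_2B=\omega_n\cap I.
$$
Take duals with respect to $\omega_n$. The middle lattice is self-dual, and the outer two are dual to each other. By (\ref{lattice.say}.1) we get $\gr_i(B^*)=\gr_iB$ for all $i$. Also $B\subset B^*$, because $B\cdot B\subset\omega_n$. Hence $B=B^*$. \qed

\section{Existence of Gorenstein blow-ups}

\begin{defn}
Let $U\subset X$ be dense and open. A {\it boundary ring} of $(X,U)$ is a 1-dimensional, CM local ring $\cO_{y,Y}$, where $Y\to X$ is a $U$-admissible blow-up and $y\notin U$. Assume that $X$ is Nagata. Then the normalization of the reduction of a boundary ring is finite, and we call its localizations at maximal ideals {\it boundary DVRs}. The quotient field of a boundary DVR is $k(\xi)$ for a generic point $\xi\in X$.
\end{defn}

\begin{thm}\label{iff.thm}
Let $X$ be a scheme and $U\subset X$ a dense, open, Gorenstein subscheme. The following are equivalent.
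\begin{enumerate}
\item Every $U$-admissible blow-up of $X$ has a $U$-admissible blow-up that is Gorenstein.
\item $X$ satisfies $\Ac{\infty}$, and there is a Gorenstein order over every boundary ring.
\end{enumerate}
If $X$ is Nagata, then these are also equivalent to the following.
\begin{enumerate}
\item[(3)] $X$ satisfies $\Ac{\infty}$ and, for every generic point $\xi\in X$, the form of $\cO_{\xi,X}$ has good reduction at every boundary DVR in $k(\xi)$.
\end{enumerate}
\end{thm}

Proof. Assume (1). Then $\Ac{\infty}$ holds by (\ref{conv.prop}). If $\cO_{y,Y}$ is a boundary ring, then a Gorenstein, $U$-admissible blow-up of $Y$ restricts over $\cO_{y,Y}$ to the spectrum of a Gorenstein order. This gives (2).

Assume (2). We run the induction of (\ref{ext.thm}) with $c=\infty$, using $\omega=\cO_Y$ at every stage. At a generic point $x\in T$, with $R=\cO_{x,X}$, the scheme $Y_R$ is Gorenstein outside its closed fiber. We need a Gorenstein blow-up of $Y_R$ with center supported in that fiber. By (\ref{compl.say}) it is enough to find one for $\hat Y:=Y_R\times_R\hat R$. Note that $\hat Y^\circ$ is Gorenstein.

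By (\ref{prep.lem}) we may assume that $(\hat Y,\hat Y^\circ,\cO_{\hat Y^\circ})$ is prepared. Indeed, the blow-up required for this descends to $Y_R$, and then extends to a blow-up of $Y$ with center over $T$. Let $F$ be the Cartier divisor of (\ref{prep.defn}) and $\eta_i$ its generic points. The local ring of $Y$ at the image of $\eta_i$ has the same completion as $\cO_{\eta_i,\hat Y}$, so it is a boundary ring. By base change we get a Gorenstein order $B_i$ over $\cO_{\eta_i,\hat Y}$.

For $n\gg1$ let ${\mathcal M}\subset\cO_{\hat Y}(nF)$ be the subsheaf of sections whose germ at $\eta_i$ lies in $B_i$ for every $i$. Let $\cA\subset{\mathcal M}$ consist of the sections $f$ with $f{\mathcal M}\subset{\mathcal M}$. This is a coherent algebra with stalk $B_i$ at $\eta_i$. Its spectrum is an admissible blow-up by (\ref{adm.say}.2), and it is $G_1$ by (\ref{prep.defn}.1). Now (\ref{pencil.prop}) gives the required blow-up. This proves (1).

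Finally let $X$ be Nagata, and let $A$ be a boundary ring with total ring of quotients $Q$. Lift generators of the normalization of $A/\sqrt0$ to $Q$. They generate an order $A'$ whose reduction is normal. By (\ref{adm.say}.2), $A'$ is a blow-up of $A$ with center supported at the closed point. Blowing up the closure of this center shows that the $A'_{\fm}$, for $\fm$ maximal, are again boundary rings. Their reductions are the boundary DVRs that come from $A$. Thus (2) implies (3) by (\ref{order.prop}).

Conversely, (3) and (\ref{order.prop}) give a Gorenstein order over each $A'_{\fm}$. Since $Q/A'=\bigoplus_{\fm}(Q/A')_{\fm}$, these are the localizations of a single order over $A$. \qed

\begin{say}[Proof of Theorem \ref{gor.thm} and of its corollaries]
In Theorem~\ref{gor.thm} the maximal ideals of the $\cO_{\xi,X}$ are principal. So (\ref{iff.thm}.3) holds by (\ref{form.say}), and the theorem follows.

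For Corollary~\ref{comp.cor}, take a reduced Nagata compactification in which $U$ is dense, blow up the complement of $U$ and apply Theorem~\ref{gor.thm}. A smooth, proper variety over a number field spreads out to a smooth, proper scheme $U$ over a localization of the ring of integers. The compactification of $U$ over the ring of integers is the required model; it is flat since $U$ is scheme theoretically dense in it.

In Corollary~\ref{serre.cor}, the equality $\nu_*[\bar D]=2[D]$ holds iff $X$ is $G_1$, by \cite[Thm.3]{kol}. This is clearly necessary for the blow-up to exist. If it holds and $\lomega_X$ is $\tfs$-dualizing, let $U$ be the set where $X$ is Gorenstein and $\lomega_X$ is invertible. It is open by (\ref{open.cor}) and contains $X^{\leq 1}$. By (\ref{adm.say}) and Theorem~\ref{gor.thm} there is a Gorenstein, $U$-admissible blow-up on which the complement of $U$ supports a Cartier divisor and $\lomega_X|_U$ extends to a line bundle. We finish as in (\ref{main.pf}). \qed
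\end{say}

\section{Examples}

The first example is of a well-known type. It shows that the blow-up in Theorem~\ref{main.thm} cannot be avoided once $c\geq 2$.

\begin{exmp}\label{ufd.exmp}
By \cite{hei}, a complete local ring of depth $\geq 2$ that contains ${\mathbb Q}$ is the completion of a local UFD $R$. Apply this to the completed cone over the complex twisted cubic. It is regular outside the closed point, so the formal fibers of $R$ are Gorenstein. As $R$ is normal of dimension 2, it satisfies $\Ac{\infty}$. A dualizing module would be reflexive of rank 1, hence free. But $R$ is not Gorenstein.
\end{exmp}

\begin{exmp}\label{curve.exmp}
Let $k$ be a field and
$$
A:=k[[t]][x,y]/(xy,\ y^2-tx^2,\ x^3).
$$
It is free over $k[[t]]$ with basis $1,x,y,x^2$, and $Q=k((t))[x,y]/(xy,y^2-tx^2)$ is a complete intersection. Here $I=(x^2)$, $J=(x,y)$ and $b_Q$ is the diagonal form $\langle 1,t\rangle$. The discriminant of every nonzero scalar multiple of $b_Q$ has odd valuation, so $b_Q$ does not have good reduction. By (\ref{order.prop}) there is no Gorenstein order over $A$. Thus $\spec A$ has no birational, Gorenstein blow-up.

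By \cite{lech}, a complete local ring of positive depth that contains a field is the completion of a local domain. Let $R$ be such a domain with $\hat R\cong A$. Its generic formal fiber is $Q$, so it satisfies $\Ac{\infty}$. A Gorenstein order over $R$ would give one over $A$. Hence the Nagata assumption cannot be dropped from Theorem~\ref{gor.thm}, even for integral schemes.
\end{exmp}

In the last example $X$ is Gorenstein in codimension $\leq 2$. It has Gorenstein blow-ups by Theorem~\ref{weak.thm}, but each of them changes the Gorenstein locus.

\begin{exmp}\label{3fold.exmp}
Grade ${\mathbb C}[u,v,w,x,y]/(xy,y^2-x^2)$ modulo 2, with $x$ even and the other variables odd. Let $X$ be the spectrum of the even part; it is CM. Then $S:=\red X$ is the cone over the Veronese surface. Set $\delta:=u^2$ and $z:=uy$. Where $\delta\neq0$, we have
$$
\cO_X=\cO_S[x,z]/(xz,\ z^2-\delta x^2).
$$
By symmetry the complement $U\subset X$ of the vertex is Gorenstein. Over $U$, the coefficient of $x^2$ generates $\shom_S(\cO_X,\cO_S)$. So the restriction of the canonical sheaf $\omega_{U/{\mathbb C}}$ to $\red U$ is that of $S$. It is isomorphic to $\cO(H)$, where $H\subset S$ is the reduced divisor $(u=0)$.

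\medskip
{\it Claim \ref{3fold.exmp}.1.} There is no proper, birational morphism $Y\to X$ that is an isomorphism over $U$ and has $Y$ Gorenstein.
\medskip

Proof. Assume the contrary. We first show that the cycle $[\operatorname{div}\delta]$ on $Y_0:=\red Y$ is divisible by 2.

Let $B$ be the local ring of $Y$ at a point of codimension 1 and $B_0:=B/\sqrt0$. Use (\ref{lattice.say}) with $A=\omega=B$. Here $I=(x^2)$, and the form on $J/I$ is $\langle1,\delta\rangle$ in the basis $x,z$. Write $B\cap\socle(Q)=\Lambda x^2$, where $\Lambda$ is a fractional ideal of $B_0$. For lattices $L,L'$ let $[L':L]$ be the difference of their lengths over a common sublattice. Duality preserves colengths, so the parity of $[L^*:L]$ is the same for all lattices $L\subset J/I$. It is even, as $\gr_1B$ is self-dual. For $L=B_0x\oplus B_0z$ we have $L^*=\Lambda x\oplus\delta^{-1}\Lambda z$, hence
$$
[L^*:L]=2[\Lambda:B_0]+\ord_{B_0}\delta.
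$$
Thus $\ord_{B_0}\delta$ is even, as claimed.

Let $\tilde S\to S$ be the blow-up of the vertex, $E\cong\PP^2$ its exceptional divisor and $\tilde H$ the strict transform of $H$. Then $\operatorname{div}\delta=2\tilde H+E$ and $\tilde H^2\cdot [E]=1$. Let $W$ be the closure of $\red U$ in $Y_0\times_S\tilde S$, with projection $\mu:W\to Y_0$. Let $H_W$ and $E_W$ be the pull-backs of $\tilde H$ and $E$. The cycle
$$
\mu_*[E_W]=[\operatorname{div}\delta]-2\mu_*[H_W]
$$
is divisible by 2 and has proper support. So for the line bundle $N:=\omega_{Y/{\mathbb C}}|_{Y_0}$, the number $(\mu^*N)^2\cdot[E_W]$ is even.

On the other hand $\mu^*N\cong\cO_W(H_W+C)$, where $C$ is a Cartier divisor supported over the vertex. By the commutativity of intersections \cite[2.4]{ful},
$$
C^2\cdot[E_W]=C\cdot E_W\cdot[C]=-2\,C\cdot H_W\cdot[C].
$$
Therefore $(\mu^*N)^2\cdot[E_W]\equiv H_W^2\cdot[E_W]=1$ modulo 2, a contradiction. \qed
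\end{exmp}

\end{document}
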